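\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage[left=3.2cm, right=3.2cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rC}{\operatorname{C}}
\newcommand{\rB}{\operatorname{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
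\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[A noncommutative Margulis superrigidity theorem]{A noncommutative Margulis superrigidity theorem \\ for lattices in product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product of $d \geq 2$ simple groups and let $\Lambda$ be any discrete subgroup of a product of $d$ rank one groups in characteristic zero. We classify all embeddings of $\rL(\Gamma)$ into amplifications of $\rL(\Lambda)$: they come from virtual homomorphisms from $\Gamma$ to $\Lambda$. Neither finite index nor property (T) is assumed. For instance, every unital endomorphism of $\rL(\PSL_2(\Z[\sqrt 2]))$ is an automorphism. We also show that this factor neither embeds into $\rL(\F_2) \ovt \rL(\F_2)$ nor contains it.
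\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $\Gamma$ and $\Lambda$ be countable groups, and denote by $u_\gamma \in \rL(\Gamma)$ and $v_\lambda \in \rL(\Lambda)$ the canonical unitaries. An $\rL(\Gamma)$-$\rL(\Lambda)$-bimodule $\sH$ is {\bf right finite} if its von Neumann dimension $\dim_\Lambda \sH$ is finite. A normal unital embedding $\rL(\Gamma) \to p(\operatorname{M}_n(\C) \otimes \rL(\Lambda))p$ turns $p(\C^n \otimes \ell^2(\Lambda))$ into a right finite bimodule, and this bimodule determines the embedding up to unitary conjugacy. We regard bimodules as unitary representations of $\Gamma \times \Lambda$, through $(\gamma, \lambda)\xi = u_\gamma \xi v_\lambda^*$.

\begin{definition}
A subgroup $\Sigma < \Gamma \times \Lambda$ is a {\bf virtual graph} if $\Sigma \cap \Gamma$ is trivial, $\Sigma \cap \Lambda$ is finite and the projection $\Gamma_0$ of $\Sigma$ to $\Gamma$ has finite index. A bimodule is {\bf standard} if it has the form $\Ind_\Sigma^{\Gamma \times \Lambda} W$, where $\Sigma$ is a virtual graph and $W$ is a finite dimensional unitary representation of $\Sigma$.
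\end{definition}

Standard bimodules are right finite, with
\begin{equation}\label{eq-dim}
\dim_\Lambda \Ind_\Sigma^{\Gamma \times \Lambda} W = \dim W \cdot [\Gamma : \Gamma_0] \, / \, |\Sigma \cap \Lambda|.
\end{equation}
When $\Lambda$ is torsion free, they correspond to the embeddings induced from $u_\gamma \mapsto \pi(\gamma) \otimes v_{\delta(\gamma)}$, where $\delta : \Gamma_0 \to \Lambda$ is an injective homomorphism and $\pi$ is a finite dimensional unitary representation of $\Gamma_0$.

\begin{definition}
A locally compact second countable (lcsc) group satisfies the {\bf contraction condition} if it is topologically simple and nonamenable, and the closure of some nontrivial conjugacy class contains the identity.
\end{definition}

\begin{example}
Let $k$ be a local field and $\mathbf G$ a simply connected $k$-isotropic almost $k$-simple group. The quotient of $\mathbf G(k)$ by its center satisfies the contraction condition, since unipotent elements are contracted by split tori.
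\end{example}

\begin{definition}
By a {\bf rank one group} we mean either a group $\mathbf H(k)$, where $k$ is a local field of characteristic zero and $\mathbf H$ is a connected almost $k$-simple group of $k$-rank one, or a nonelementary word hyperbolic group.
\end{definition}

Fix $d \geq 2$. Let $G_1, \dots, G_d$ satisfy the contraction condition and let $\Gamma < G = \prod_{i=1}^d G_i$ be a lattice whose projection to each $G_i$ is dense. Let $H_1, \dots, H_d$ be rank one groups and let $\Lambda < H = \prod_{j=1}^d H_j$ be an arbitrary discrete subgroup. In particular, $\Lambda$ may be reducible, have infinite covolume, or lie in a product of fewer factors. Our main result is a von Neumann algebraic counterpart of Margulis' superrigidity theorem \cite[Chapter VII]{Ma91}.

\begin{letterthm}[Superrigidity for embeddings]\label{thmA}
Every right finite $\rL(\Gamma)$-$\rL(\Lambda)$-bimodule is a direct sum of standard bimodules. If some $H_j$ is discrete, every such bimodule is zero.
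\end{letterthm}

Mostow--Margulis strong rigidity describes the isomorphisms between lattices. Its operator algebraic counterpart is Connes' rigidity conjecture for lattices (see \cite[Section 5]{Ho21}), which motivated the noncommutative factor theorem of Boutonnet and Houdayer \cite{BH22}. For lattices with property (T) in characteristic zero, a proof of the conjecture is given in the recent preprint \cite{OAI26}. That work allows any icc group $\Lambda$, and describes the bimodules that are finite on \emph{both} sides.

Superrigidity describes all homomorphisms, and Theorem \ref{thmA} accordingly assumes finiteness on one side only. It covers embeddings of infinite index, and lattices with the Haagerup property. Complete descriptions of embeddings were obtained before for specially designed factors, namely certain Bernoulli crossed products \cite{PV21} and factors of wreath-like products \cite{CIOS}. We know of no earlier one for factors of lattices. The form of the standard bimodules goes back to \cite{Va07}.

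The proof of Theorem \ref{thmA} has three steps. Firstly, we induce $\rB(\sH)$ to $G \times H$ and use boundary maps to match each $G_j$ with one $H_j$. This follows the pattern of Monod and Shalom's cocycle superrigidity theorem \cite{MS04}, with Ozawa's boundary argument \cite{Oz03} as the analytic tool. Secondly, we consider the operators on $\sH$ that are continuous for $G_j \times H_j$. Continuous elements of this kind were used in \cite{BBHP20, BH22}. The main new point is that they generate an \emph{atomic} von Neumann algebra (Theorem \ref{thm-atomic}). Thirdly, we extract a virtual graph from the stabilizers of the atoms.

Next, we specialize to arithmetic groups. Let $K$ be a number field, $V$ a finite set of places containing the archimedean ones, and $\sO$ the ring of $V$-integers. Let $K', V', \sO'$ be another such triple. We write $\PSL_2 = \operatorname{SL}_2/\{\pm 1\}$.

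\begin{letterthm}[Embeddings of arithmetic group factors]\label{thmB}
Assume that $d = |V| \geq 2$ and $|V'| \leq d$. Set $M = \rL(\PSL_2(\sO))$ and let $t > 0$.
\begin{itemize}
\item[$(\rm i)$] $M$ embeds unitally into $\rL(\PSL_2(\sO'))^t$ if and only if $t$ is an integer and the ring $\sO$ embeds into $\sO'$.
\item[$(\rm ii)$] Every unital embedding $M \to M^t$ has Jones index $t^2$. In particular, every unital endomorphism of $M$ is an automorphism.
\item[$(\rm iii)$] $M$ embeds into no amplification of a tensor product of $d$ von Neumann algebras of nonelementary hyperbolic groups.
\end{itemize}
\end{letterthm}

Thus the factors $\rL(\PSL_2(\Z[1/p]))$, for $p$ prime, are pairwise nonembeddable, although all these groups are measure equivalent to $\F_2 \times \F_2$.

Finally, the atomicity theorem restricts commuting subalgebras. Drimbe, Hoff and Ioana \cite{DHI16} proved that irreducible lattices in products of rank one groups give prime factors. For $\PSL_2(\Z[\sqrt 2])$, $\PSL_2(\Z[1/p])$ and similar groups we prove more.

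\begin{letterthm}[Commuting subalgebras]\label{thmC}
Let $H_2$ be a rank one group and let $\Lambda < \PSL_2(\C) \times H_2$ be a discrete subgroup whose first projection is injective. If $Q \subset \rL(\Lambda)$ is a von Neumann subalgebra with no amenable direct summand, then $Q' \cap \rL(\Lambda)$ is amenable.
\end{letterthm}

Two questions are left open. Theorem \ref{thmA} does not treat targets with more than $d$ factors. Theorem \ref{thmC} is weaker than the strong solidity asked for in \cite{Io18}.

{\hypersetup{linkcolor=black} \tableofcontents}

\section{Boundary maps for cofinite actions}

Let $\sA$ be a von Neumann algebra with separable predual and a faithful normal semifinite trace $\Tr$. Let $\beta$ be a continuous trace preserving action on $\sA$ of a unimodular lcsc group $H$. For $a \in \sA_+$, set $T_H(a) = \int_H \beta_h(a) \dd h$, an element of the extended positive cone of $\sA^H$. For positive $a$ and $b$, we write $\Tr(ab)$ for $\Tr(b^{1/2} a b^{1/2})$. Unimodularity gives $\Tr(T_H(a) b) = \Tr(a T_H(b))$.

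Assume that $T_H(k) = 1$ for some $k \in \sA_+$, and put $\Tr^H(z) = \Tr(zk)$ for $z \in \sA^H_+$. Then $\Tr^H \circ T_H = \Tr$. Applying this to $z^* k z$ with $z \in \sA^H$ shows that $\Tr^H$ is a trace. Applying it to $z^{1/2} k' z^{1/2}$, where $T_H(k') = 1$, shows that $\Tr^H$ does not depend on $k$. It is faithful, normal and semifinite.

We call $k \in \sA_+$ a {\bf fundamental element} if $k$ is injective, $T_H(k) = 1$ and $\Tr(k) < \infty$. The action is {\bf cofinite} if it has a fundamental element. This is a variant of the finite trace fundamental domains of \cite{IPR19}. A {\bf symmetry} is a trace preserving automorphism of $\sA$ commuting with $\beta$. For a fundamental element $k$ and a symmetry $\theta$, we have
\begin{equation}\label{eq-HB}
\theta(k) - k \in \overline{\operatorname{span}} \left\{ \beta_s(x) - x \mid s \in H, \ x \in \rL^1(\sA) \right\} \subset \rL^1(\sA).
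\end{equation}
Indeed, the annihilator of the right hand side is $\sA^H$, on which $k$ and $\theta(k)$ both define $\Tr^H$. So \eqref{eq-HB} follows from the Hahn--Banach theorem.

A rank one group $H$ acts properly on a proper Gromov hyperbolic space $X$: its symmetric space, its tree or its Cayley graph. Fix $o \in X$ and set $Y = \partial X$. We use the following standard facts.
\begin{itemize}
\item For $f \in \rC(X \cup Y)$ and $s \in H$, the function $h \mapsto f(hso) - f(ho)$ lies in $\rC_0(H)$.
\item The pointwise stabilizer of three distinct points of $Y$ is compact.
\item The action on $Y$ is topologically amenable. That is, there are nonnegative functions $m_n \in \rC_c(Y \times H)$ with $\int_H m_n(y, h)^2 \dd h = 1$ for all $y$, such that for every $s \in H$,
$$\varepsilon_n(s)^2 := \sup_{y \in Y} \int_H |m_n(sy, sh) - m_n(y, h)|^2 \dd h \to 0.$$
\end{itemize}
For the last fact, see \cite{AD02} when $Y = H/P$ with $P$ a minimal parabolic subgroup, and \cite{Ad94} for hyperbolic groups.

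A {\bf boundary map} is an $H$-equivariant completely positive map $\rC(Y) \to \sA$. If $a \in \sA_+$ is nonzero and $T_H(a)$ is bounded, then any $y_0 \in Y$ gives a nonzero boundary map
\begin{equation}\label{eq-trivial}
f \mapsto \int_H f(hy_0) \beta_h(a) \dd h.
\end{equation}
Its range is fixed by every symmetry that fixes $a$.

The next two lemmas are the two halves of Ozawa's argument \cite{Oz03}, adapted to this setting. Related versions appear in \cite{BDV17, BIP18}.

\begin{lem}\label{lem-dichotomy}
Let a rank one group $H$ act cofinitely on $\sA$, and let $L$ and $L'$ be commuting groups of symmetries. Then $\sA^L$ contains a fundamental element, or there is a nonzero boundary map with values in $\sA^{L'}$.
\end{lem}

\begin{proof}
Let $k$ be a fundamental element. Let $z$ be the supremum of the projections of $\sA^L$ of finite trace. It is fixed by $H$, $L$ and $L'$. If $z = 1$, there is a trace preserving conditional expectation $\sA \to \sA^L$. It is faithful, normal and $H$-equivariant, so it maps $k$ to a fundamental element.

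Assume that $z \neq 1$, and replace $\sA$ and $k$ by their compressions to $1 - z$. Now $\rL^2(\sA)$ has no nonzero $L$-invariant vector. By the Alaoglu--Birkhoff theorem, some net $(R_n)$ of convex combinations of elements of $L$ tends to $0$ strongly on $\rL^2(\sA)$. Define $H$-equivariant ucp maps
$$\Phi_n : \rC(X \cup Y) \to \sA : f \mapsto \int_H f(ho) \beta_h(R_n k) \dd h,$$
and let $\Phi$ be a pointwise ultraweak cluster point.

Fix $b \in \sA$ with $0 \leq b \leq k$. Since $k$ is injective, the functionals $\Tr(b \, \cdot \,)$ obtained in this way separate the points of $\sA$. For $F \in \rC_b(H)$ and $x \in \rL^1(\sA)$, set
$$I_n(F, x) = \int_H F(h) \Tr(b \, \beta_h(R_n x)) \dd h.$$
As $T_H(b) \leq 1$, we have $|I_n(F, x)| \leq 2 \|F\|_\infty \|x\|_1$. If $F \in \rC_c(H)$ and $x \in \rL^1(\sA) \cap \rL^2(\sA)$, then $|I_n(F, x)| \leq \|F\|_1 \|b\|_2 \|R_n x\|_2 \to 0$. By density, $I_n(F, x) \to 0$ for all $F \in \rC_0(H)$ and $x \in \rL^1(\sA)$. In particular, $\Phi$ vanishes on $\rC_0(X)$ and descends to a unital boundary map.

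Let $f \in \rC(X \cup Y)$ and put $F(h) = f(ho)$. For $s \in H$ and $x \in \rL^1(\sA)$, we have
$$I_n(F, \beta_s(x) - x) = I_n(F(\, \cdot \, s^{-1}) - F, x) \to 0.$$
By \eqref{eq-HB}, for every $\theta \in L'$,
$$\Tr\big(b \, (\theta(\Phi_n(f)) - \Phi_n(f))\big) = I_n(F, \theta(k) - k) \to 0.$$
Hence $\theta \circ \Phi = \Phi$.
\end{proof}

\begin{lem}\label{lem-state}
Let a product $H = H_1 \times \dots \times H_d$ of rank one groups act cofinitely on $\sA$, and let $L$ be a group of symmetries. Assume that for every $j$ there is a unital $H_j$-boundary map $\Phi_j : \rC(Y_j) \to \sA$ whose range is fixed by $L$ and by all $H_l$ with $l \neq j$. Then $L$ fixes a state on $\sA$.
\end{lem}

\begin{proof}
Fix $j$, and let $B$ be the algebra of elements fixed by $L$ and by all $H_l$ with $l \neq j$. By Kasparov's Stinespring and stabilization theorems, there are linear maps $f \mapsto f_r \in B$, for $r \geq 1$, such that $\sum_r f_r^* g_r = \Phi_j(\overline f g)$ for all $f, g \in \rC(Y_j)$. Take the functions $m_n$ for $H_j$ and put $F^h(y) = m_n(h^{-1}y, h^{-1})$. Define a completely positive map on $\rL^1(\sA)$ by
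$$\rho_{j, n}(x) = \int_{H_j} \sum_r F^h_r \, \beta_h(x) \, (F^h_r)^* \dd h.$$
It commutes with $L$ and with $H_l$ for $l \neq j$. It preserves the trace, because $F^h(hy) = m_n(y, h^{-1})$ and so
$$\Tr(\rho_{j, n}(x)) = \int_{H_j} \Tr\big(x \, \Phi_j(m_n(\, \cdot \,, h^{-1})^2)\big) \dd h = \Tr(x).$$
For $s \in H_j$, the element $\rho_{j, n}(\beta_s(x))$ is given by the same integral with $F^{hs^{-1}}$ in place of $F^h$. Moreover $F^{hs^{-1}}(hy) = m_n(sy, sh^{-1})$. The Cauchy--Schwarz inequality then gives
$$\|\rho_{j, n}(\beta_s(x) - x)\|_1 \leq 2 \varepsilon_n(s) \|x\|_1 \quad \text{for all } x \geq 0.$$

Set $\rho_n = \rho_{1, n} \circ \dots \circ \rho_{d, n}$. These contractions satisfy $\|\rho_n(\beta_s(x) - x)\|_1 \to 0$ for all $x$ and all $s \in \bigcup_j H_j$, hence for all $s \in H$. Let $k$ be a fundamental element. By \eqref{eq-HB}, $\|\theta(\rho_n(k)) - \rho_n(k)\|_1 \to 0$ for every $\theta \in L$. So any cluster point of the states $\Tr(\rho_n(k) \, \cdot \,)/\Tr(k)$ is $L$-invariant.
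\end{proof}

\section{Continuous elements in right finite bimodules}

Until Lemma \ref{lem-normal}, the groups $G_1, \dots, G_d$ are arbitrary lcsc groups and $\Gamma < G = \prod_i G_i$ is any lattice. As before, $\Lambda$ is a discrete subgroup of a product $H$ of $d$ rank one groups. Set $\Delta = \Gamma \times \Lambda$ and $\widehat G_i = \prod_{l \neq i} G_l$. Let $\sH \neq 0$ be a unitary representation of $\Delta$ whose restriction to $\Lambda$ is a normal $\rL(\Lambda)$-module of finite dimension. For $\sigma \in \Delta$ and $a \in \rB(\sH)$, write $\sigma \cdot a = \sigma a \sigma^{-1}$.

Embed $\sH$ into $\ell^2(\Lambda) \otimes \ell^2$ and compress the projection onto $\delta_e \otimes \ell^2$. We get a trace class operator $k_0 \geq 0$ with $\sum_{\lambda \in \Lambda} \lambda \cdot k_0 = 1$. So for every subgroup $S < \Lambda$, the trace $\Tr^S$ on $\rB(\sH)^S$ is defined. It is invariant under the normalizer of $S$ in $\Delta$. The trace $\Tr^\Lambda$ is finite. More generally, $\Tr^S(z) \leq \Tr(k_0)$ whenever $z$ is an $S$-invariant projection whose translates indexed by $\Lambda/S$ are orthogonal.

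Consider the induced algebra
$$\sA = \left\{ F \in \rL^\infty(G \times H, \rB(\sH)) \mid F(w\sigma) = \sigma^{-1} \cdot F(w) \text{ for all } \sigma \in \Delta \right\},$$
with the trace $\Tr(F) = \int_{(G \times H)/\Delta} \Tr(F(w)) \dd w$. The group $G \times H$ acts on $\sA$ by left translations and preserves the trace. For $g$ in a fixed fundamental domain of $G/\Gamma$, put
$$\iota(f)(g, h) = \sum_{\lambda \in \Lambda} f(h\lambda) \, \lambda \cdot k_0.$$
This defines an $H$-equivariant normal ucp map $\iota : \rL^\infty(H) \to \sA$, and $\Tr \circ \iota$ is a Haar measure.

For $J \subset \{1, \dots, d\}$, let $\sA_J$ be the algebra of elements fixed by all $H_l$ with $l \notin J$, and let $\Tr_J$ be the trace on it defined in Section 2. We write $T_j = T_{H_j}$, $\sA_j = \sA_{\{j\}}$ and $\Tr_j = \Tr_{\{j\}}$. Choose bounded, strictly positive probability densities $\varphi_j$ on $H_j$. Then $k_J = \iota(\prod_{j \in J} \varphi_j)$ is a fundamental element for the action of $\prod_{j \in J} H_j$ on $\sA_J$. Also $\Tr_J = \Tr_{J \setminus \{j\}} \circ T_j$ for $j \in J$.

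We say that $G_i$ is {\bf elementary in direction} $j$ if there is a nonzero $H_j$-boundary map with values in $\sA_j^{G_i}$.

\begin{prop}\label{prop-matching}
Assume that no $G_i$ fixes a state on $\sA$. After replacing $\sH$ by a nonzero subrepresentation and permuting the $G_i$, the group $G_j$ is nonelementary in direction $j$, for every $j$.
\end{prop}

\begin{proof}
Suppose that $G_i$ is elementary in direction $j$. Consider the boundary maps $\Phi$ with values in $\sA_j^{G_i}$. They may be compressed by elements of $\sA^{G_i \times H}$, which contains $\Phi(1)$. They may also be summed when the values $\Phi(1)$ are orthogonal projections. By maximality, one of them is such that $q = \Phi(1)$ is a projection dominating the support of $\Psi(1)$ for every other one $\Psi$. This projection is unique, so it is $G \times H$-invariant. It is therefore a constant function, whose value commutes with $\Delta$.

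Replace $\sH$ by $q\sH$, and repeat this for each pair $(i, j)$ in turn. The hypothesis and nonelementarity pass to subrepresentations, and so does the existence of a unital boundary map. We may thus assume that whenever $G_i$ is elementary in direction $j$, a unital boundary map witnesses it.

By Lemma \ref{lem-state}, each $G_i$ is nonelementary in some direction $j(i)$. By Lemma \ref{lem-dichotomy}, the algebra $\sA_{j(i)}^{\widehat G_i}$ contains a fundamental element. By \eqref{eq-trivial}, every $G_l$ with $l \neq i$ is elementary in direction $j(i)$. So $i \mapsto j(i)$ is injective, hence bijective.
\end{proof}

For the rest of this section, we assume that $G_j$ is nonelementary in direction $j$ for every $j$. Set $N_j = \sA_j^{\widehat G_j}$. By Lemma \ref{lem-dichotomy}, $N_j$ contains a fundamental element for the action of $H_j$ on $\sA_j$.

\begin{lem}\label{lem-measure}
Let $a \in \rB(\sH)_+$ be nonzero and fixed by a subgroup $\Sigma < \Delta$. If $\sum_{\sigma \in \Delta/\Sigma} \sigma \cdot a$ is bounded, then for every $j$, the group $\Sigma$, acting through $H_j$, fixes no probability measure on $Y_j$.
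\end{lem}

\begin{proof}
If $\Sigma$ fixed $\nu$, then $\Phi(f)(g, h) = \sum_{\sigma \in \Delta/\Sigma} (h_j \sigma \nu)(f) \, \sigma \cdot a$ would define a nonzero boundary map with values in $\sA_j^G$.
\end{proof}

We view the elements of $N_j$ as functions on $G_j \times H_j$, on which $\Delta$ acts by right translations. Call $x \in N_j$ {\bf continuous} if its orbit map under $G \times H$ is norm continuous. Continuous elements form a weakly dense $\rC^*$-subalgebra, and they are represented by norm continuous functions. Let $\sD_j \subset \rB(\sH)$ be the von Neumann algebra generated by their values. It is $\Delta$-invariant, and every element of $N_j$ takes values in $\sD_j$ almost everywhere.

\begin{thm}\label{thm-atomic}
The algebra $\sD_j$ is a direct product of type $\rm I$ factors.

Moreover, let $z$ be a minimal central projection of $\sD_j$ and write $\sD_j z \cong \rB(\sK)$. Let $\Sigma < \Delta$ be the stabilizer of $z$, and let $C$ be the closure of its image in $G_j \times H_j$. Then the action of $\Sigma$ on $\rB(\sK)$ is given by a continuous homomorphism $\kappa : C \to \sU(\sK)/\mathbb T$. For every continuous $x \in N_j$, we have
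\begin{equation}\label{eq-kappa}
x(wc) z = \kappa(c)^{-1} \, x(w) z \, \kappa(c) \quad \text{for all } w \in G_j \times H_j, \ c \in C.
\end{equation}
\end{thm}

\begin{proof}
We may assume that $j = 1$. Write $N = N_1$ and $\sD = \sD_1$. Let $x_1 \in N$ be a fundamental element and put $q_n = \mathbf 1_{[1/n, \infty)}(x_1)$. Then $q_n \nearrow 1$, $T_1(q_n) \leq n$ and $\Tr_1(q_n) < \infty$. Fix $n$ and write $q = q_n$.

Let $l \neq 1$. The action of $H_l$ on $q \sA_{\{1, l\}} q$ is cofinite, with fundamental element $q k_{\{l\}} q$. The group $\sU(qNq)$, acting by conjugation, and the group $G_l$ are commuting groups of symmetries of this action. Suppose that $\Phi$ is a nonzero boundary map into the $G_l$-fixed points. Since $T_1(q)$ is bounded, $T_1 \circ \Phi$ is then a nonzero boundary map into $\sA_l^{G_l}$, which is impossible. So Lemma \ref{lem-dichotomy} gives a fundamental element $x_l \in q \sA_{\{1, l\}} q$ that commutes with $qNq$. Put
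$$y_n = x_2^{1/2} \cdots x_{d-1}^{1/2} \, x_d \, x_{d-1}^{1/2} \cdots x_2^{1/2}.$$
This is an injective positive element of $q \sA q$ that commutes with $qNq$. Applying $T_d, \dots, T_2$ in succession turns $y_n$ into $q$. Hence $\Tr(y_n) = \Tr_1(q) < \infty$, and $y_n(w)$ is a trace class operator for almost every $w \in G \times H$.

Choose a separable, weakly dense, translation invariant $\rC^*$-algebra $N^0 \subset N$ of continuous elements. By invariance, the algebra $\{x(w) \mid x \in N^0\}$ does not depend on $w$. By weak density, it generates $\sD$. By separability, the following hold for almost every $w$ and all $n$:
\begin{itemize}
\item the projections $q_n(w)$ belong to $\sD$ and increase to $1$;
\item $q_n(w) \sD q_n(w)$ commutes with $y_n(w)$, which is compact and injective on $q_n(w)\sH$.
\end{itemize}
The eigenspaces of $y_n(w)$ give a separating family of finite dimensional normal representations of $q_n(w) \sD q_n(w)$. This algebra is therefore a direct product of matrix algebras. It follows that $\sD$ is a direct product of type I factors, and that $q_n(w) z$ has finite rank on $\sK$.

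Since $\|x_1 - x_1 q_n\| \leq 1/n$, the operator $x_1(w) z$ is compact on $\sK$ for almost every $w$. It is also nonzero. Convolving $x_1$ with a function in $\rC_c(G_1 \times H_1)_+$, we see that the irreducible $\rC^*$-algebra
$$B = \{x(e) z \mid x \in N \text{ continuous}\} \subset \rB(\sK)$$
contains a nonzero compact operator, hence all of them. For $\sigma \in \Sigma$ we have $\sigma \cdot (x(e)z) = x(\sigma^{-1}) z$. So the action of $\Sigma$ on $B$ comes from a point-norm continuous action of $C$. This action preserves the compact operators, because that of $\Sigma$ does. It is thus implemented by a continuous homomorphism $\kappa : C \to \sU(\sK)/\mathbb T$. Equation \eqref{eq-kappa} holds for $c$ in the image of $\Sigma$, and extends to $C$ by continuity.
\end{proof}

The algebraic structure of the groups $H_j$ enters only through the next lemma.

\begin{lem}\label{lem-normal}
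Let $E$ be a closed subgroup of a rank one group $H_j$ that fixes no probability measure on $Y_j$. Let $E^0 \lhd E$ be closed and noncompact. Then there is a compact normal subgroup $W \lhd E$ such that $E^0 W$ is open in $E$.
\end{lem}

\begin{proof}
This is clear if $H_j$ is discrete. Otherwise, restricting scalars, we view $H_j$ as the group of $k$-points of a semisimple group of $k$-rank one, where $k$ is $\R$ or $\mathbb Q_p$. Let $\mathbf L$ be the Zariski closure of $E$.

The unipotent radical of $\mathbf L$ is trivial, since otherwise $E$ would lie in a proper parabolic subgroup and fix a point of $Y_j$. The central torus of $\mathbf L^\circ$ is anisotropic, since otherwise $E$ would preserve a pair of points. As $E$ is noncompact, $\mathbf L^\circ$ has exactly one isotropic almost $k$-simple factor. Let $\mathfrak s$ be its Lie algebra. The adjoint homomorphism $\phi : E \to \Aut(\mathfrak s)$ is proper, and the Zariski closure of its image contains the inner automorphisms. Set $W = \ker \phi$.

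The closed subgroups $\phi(E^0)$ and $\phi(E)$ are Lie groups over $k$. Their Lie algebras are normalized by $\phi(E)$, so each is $0$ or $\mathfrak s$. If the two are equal, then $\phi(E^0)$ is open in $\phi(E)$ and we are done. Otherwise $\phi(E^0)$ is a discrete normal subgroup of the open subgroup $\phi(E)$. Each of its elements then commutes with a neighborhood of the identity, and so is trivial. This gives $E^0 \subset W$, a contradiction.
\end{proof}

Now assume that the $G_i$ satisfy the contraction condition and that $\Gamma$ projects densely to each of them. Every continuous homomorphism from $G_i$ to a group with a bi-invariant metric is then trivial, because it kills a nontrivial conjugacy class. This applies to discrete groups and to compact metrizable groups. In particular, $G_i$ is unimodular, and finite index subgroups of $\Gamma$ still project densely to $G_i$.

\begin{prop}\label{prop-stabilizer}
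The group $H_j$ is not discrete. For every minimal central projection $z \in \sD_j$, the stabilizer of $z$ in $\Lambda$ has relatively compact image in $H_j$.
\end{prop}

\begin{proof}
We take $j = 1$ and keep the notation of Theorem \ref{thm-atomic} and its proof. Put $S = \Sigma \cap \Lambda$ and $C^0 = C \cap H_1$, so that $C^0$ contains the image of $S$. The trace $\Tr^S$ is finite on $P = \rB(z\sH)^S$ and $\Sigma$-invariant. The $\Gamma$-translates of the projection $\sum_{\lambda \in \Lambda/S} \lambda \cdot z$ are equal or orthogonal, and $\Tr^\Lambda$ is finite. Hence $\Sigma$ projects onto a finite index subgroup of $\Gamma$, and $C$ has dense image in $G_1$.

\smallskip
\emph{Firstly, we show that $C/C^0 \to G_1$ is an isomorphism of topological groups.} The group $C/C^0$ acts properly on $Z = G_1 \times H_1/C^0$ by right translations. For $f \in \rC_c(Z)$, set
$$a_f = \int_{G_1 \times H_1} f(w) \, x_1(w) z \dd w.$$
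This operator is bounded, because $\int_{H_1} x_1(g, h) \dd h = 1$ for almost every $g$. For $\sigma \in \Sigma$ we have $\sigma \cdot a_f = a_{f(\, \cdot \, \sigma)}$. In particular $a_f \in P$. So $m(f) = \Tr^S(a_f)$ is a Radon measure on $Z$ that is invariant under $\Sigma$, hence under $C$. Its projection to $G_1$ is a Haar measure.

Fix a compact set $D \subset Z$ with $m(D) > 0$ and a compact set $D_1 \subset G_1$. The translates $Dc$, for $c \in C$ lying over $D_1$, have equal measure and are contained in a fixed set of finite measure. So there is a finite maximal disjoint family of them. As the action on $Z$ is proper, the elements $c$ lying over $D_1$ form a relatively compact set modulo $C^0$. Thus the injective homomorphism $C/C^0 \to G_1$ is proper. Its image is dense, so it is an isomorphism.

Let $E$ be the closure of the projection of $C$ to $H_1$. Then $C^0 \lhd E$, and we obtain a continuous homomorphism $\rho : G_1 \cong C/C^0 \to E/C^0$.

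\smallskip
\emph{Secondly, we show that $\rho$ is nontrivial.} Otherwise $C = G_1 \times C^0$. For $s \in S$, the commutator of lifts of $\kappa(g)$ and $\kappa(s)$ is a scalar. It defines a continuous character of $g \in G_1$, which must be trivial. So the lifts of $\kappa(g)$, viewed in $\sD z$, are fixed by $S$. Thus $\kappa|_{G_1}$ is a continuous homomorphism into $\sU(P)/\mathbb T$. This group has a bi-invariant metric, given by $\Tr^S$, so $\kappa|_{G_1}$ is trivial.

By \eqref{eq-kappa}, the function $x(g, h) z$ does not depend on $g$. This holds for continuous $x$, and so for all $x \in N$. The same is then true with $z$ replaced by any $\Delta$-translate, and hence by the sum $r$ of these translates. It follows that $x_1 r \in \sA_1$ is $G$-invariant, with $T_1(x_1 r) = r \neq 0$. By \eqref{eq-trivial}, $G_1$ is elementary in direction $1$, a contradiction.

\smallskip
Since $\rho$ is nontrivial, $H_1$ is not discrete. By Lemma \ref{lem-measure} applied to $a = z$, the group $E$ fixes no probability measure on $Y_1$. Suppose that $C^0$ is noncompact, and take $W$ as in Lemma \ref{lem-normal}. As $E/C^0W$ is discrete, $\rho$ takes values in the compact group $C^0W/C^0$. It is then trivial, a contradiction. So $C^0$ is compact.
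\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\sH \neq 0$ be a right finite bimodule. By Zorn's lemma, the first assertion follows once we find a nonzero standard subbimodule of $\sH$.

The restriction of $\sH$ to $\Gamma$ is contained in a multiple of the regular representation. So the construction of $\iota$, with the roles of $\Gamma$ and $\Lambda$ exchanged, gives a $G$-equivariant ucp map $\rL^\infty(G) \to \sA$. As $G_i$ is nonamenable, it fixes no state on $\sA$. By Proposition \ref{prop-matching}, we may assume that $G_j$ is nonelementary in direction $j$ for all $j$. Proposition \ref{prop-stabilizer} then shows that no $H_j$ is discrete, which proves the second assertion.

Let $\Omega_j$ be the set of minimal central projections of $\sD_j$, and put $\Omega = \prod_j \Omega_j$. For $\omega = (z_1, \dots, z_d) \in \Omega$, set
$$a_\omega = z_d \cdots z_2 \, z_1 \, z_2 \cdots z_d.$$
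By Theorem \ref{thm-atomic}, $\sum_{\omega} a_\omega = 1$. Also $\sigma \cdot a_\omega = a_{\sigma \omega}$ for $\sigma \in \Delta$. Fix $\omega$ with $a_\omega \neq 0$ and let $\Sigma < \Delta$ be its stabilizer.

By Proposition \ref{prop-stabilizer}, the group $S = \Sigma \cap \Lambda$ is relatively compact in $H$, hence finite. Therefore
$$\Tr(a_\omega) = \Tr^\Lambda\Big(\sum_{\lambda \in \Lambda} \lambda \cdot a_\omega\Big) \leq |S| \Tr^\Lambda(1) < \infty.$$
Give each $\Lambda$-orbit $O \subset \Omega$ the mass $\Tr^\Lambda(\sum_{\omega' \in O} a_{\omega'})$. This defines a finite $\Gamma$-invariant measure on $\Lambda \backslash \Omega$, for which $\Lambda\omega$ is an atom. So $\Sigma$ projects onto a finite index subgroup of $\Gamma$.

Let $\widetilde\Sigma$ be the commensurator of $\Sigma$ in $\Delta$. We claim that $[\widetilde\Sigma : \Sigma] < \infty$. It suffices to show that $\widetilde\Sigma \cap \Lambda$ is finite. Let $\Lambda_0$ be the projection of $\Sigma$ to $\Lambda$, and let $\lambda \in \widetilde\Sigma \cap \Lambda$. For $\mu$ in a finite index subgroup of $\Lambda_0$, we have $\lambda \mu \lambda^{-1} \mu^{-1} \in S$. Hence $\lambda$ centralizes a finite index subgroup of $\Lambda_0$. It therefore fixes the limit set of $\Lambda_0$ in $Y_j$ pointwise, for every $j$. By Lemma \ref{lem-measure}, this limit set has at least three points. So $\widetilde\Sigma \cap \Lambda$ is relatively compact in $H$, and the claim follows.

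Let $q \neq 0$ be a spectral projection of $a_\omega$ with $q \leq c\, a_\omega$ for some $c > 0$. It has finite rank and is $\Sigma$-invariant, and
$$\sum_{\sigma \in \Delta/\Sigma} \Tr(q \, (\sigma \cdot q)) \leq c \Tr(q) < \infty.$$
The summand is constant on the $\Sigma$-orbits in $\Delta/\Sigma$. So if $q \, (\sigma \cdot q) \neq 0$, the orbits of $\sigma\Sigma$ and $\sigma^{-1}\Sigma$ are finite, that is, $\sigma \in \widetilde\Sigma$. Let $W$ be the span of $\widetilde\Sigma \, q \sH$. It is finite dimensional, and its translates indexed by $\Delta/\widetilde\Sigma$ are pairwise orthogonal. Thus $\sH$ contains $\Ind_{\widetilde\Sigma}^\Delta W$.

It remains to check that $\widetilde\Sigma \cap \Gamma$ is trivial. This group preserves $W$ and acts by a multiple of a subrepresentation of the regular representation, so it is finite. It is normalized by a finite index subgroup of $\Gamma$, hence centralized by a smaller one. That subgroup projects densely to each $G_i$, and $G_i$ has trivial center. So $\widetilde\Sigma \cap \Gamma$ is trivial and $\widetilde\Sigma$ is a virtual graph.
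\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The group $\Gamma = \PSL_2(\sO)$ is a lattice in $G = \prod_{v \in V} \PSL_2(K_v)$, and its projections are dense by strong approximation. The group $\Lambda = \PSL_2(\sO')$ is discrete in $\prod_{v \in V'} \PGL_2(K'_v)$. Adding factors if necessary, we may apply Theorem \ref{thmA}. Its second assertion, applied to a product of hyperbolic groups, gives $(\rm iii)$.

Let $\Sigma < \Gamma \times \Lambda$ be a virtual graph. Its projection to $\Lambda$ is not virtually solvable, so it is Zariski dense in $\PGL_2$ and has no nontrivial finite normal subgroup. Hence $\Sigma$ is the graph of an injective homomorphism $\delta : \Gamma_0 \to \Lambda$. By Margulis' superrigidity theorem for $V$-arithmetic groups \cite[Chapter VIII, Theorem C]{Ma91}, there are a field embedding $\phi : K \to K'$ and $g \in \PGL_2(K')$ such that $\delta(\gamma) = g \phi(\gamma) g^{-1}$ for all $\gamma \in \Gamma_0$.

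For some $n \geq 1$, the group $\Gamma_0$ contains all elementary matrices with off-diagonal entry in $n\sO$. So it contains elements of trace $\pm(2 + n^2 a)$ for every $a \in \sO$. As $\sO'$ is integrally closed, we get $n^2 \phi(\sO) \subset \sO'$. The ring $\phi(\sO)$ is then integral over $\sO'$, and so $\phi(\sO) \subset \sO'$. By \eqref{eq-dim}, every standard bimodule has integral dimension. This proves the direct implication in $(\rm i)$, and the converse is clear.

Assume now that $\sO' = \sO$. Then $\phi$ is an automorphism of finite order, and $\delta$ extends to an automorphism of $G$ that preserves the Haar measure. Hence $[\Gamma : \delta(\Gamma_0)] = [\Gamma : \Gamma_0]$, and every standard bimodule has equal left and right dimensions. Both dimensions of the bimodule of an embedding $M \to M^t$ are therefore equal to $t$. Their product is the Jones index, which proves $(\rm ii)$.
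\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $Q' \cap \rL(\Lambda)$ is not amenable. By \cite[Lemma 2.2]{Ha85}, every nonamenable finite von Neumann algebra has a nonzero central summand containing unitaries $w_1, \dots, w_n$ with $\|\sum_r w_r \otimes \overline{w_r}\|_{\min} < n$. Apply this to $Q' \cap \rL(\Lambda)$, and then to the compression of $Q$ to the summand obtained. We get a nonzero projection $p \in \rL(\Lambda)$ and two commuting countable groups $G_1, G_2 < \sU(p\rL(\Lambda)p)$. By the Powers--St{\o}rmer inequality, neither of them fixes a state on $\rB(\sH)$, where $\sH = p\ell^2(\Lambda)$.

We apply Section 3 with $H_1 = \PSL_2(\C)$ and the discrete group $\Gamma = G = G_1 \times G_2$. A fundamental domain of $H/\Lambda$ gives a $G$-equivariant embedding $\rB(\sH) \subset \sA$, so no $G_i$ fixes a state on $\sA$. By Proposition \ref{prop-matching}, we may assume that Theorem \ref{thm-atomic} applies.

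For $w \in G_1$, the function $(g, h) \mapsto g^{-1} \cdot w$ is a continuous element of $N_1$. So $G_1$ acts on $\sH$ by elements of $\sD_1$. On the other hand, $G_2$ commutes with $\sD_1$, because the elements of $N_1$ are $G_2$-invariant. Fix a minimal central projection $z \in \sD_1$ and write $z\sH = \sK \otimes \mathscr X$ with $\sD_1 z = \rB(\sK) \otimes 1$. Then $G_1$ acts on $\sK$ and $G_2$ acts on $\mathscr X$. Let $S < \Lambda$ be the stabilizer of $z$, and let $E$ be the closure of its image in $\PSL_2(\C)$.

Firstly, assume that $E$ is not discrete. If its Lie algebra is solvable, then $E$ preserves a point or a pair of points of the sphere, and is amenable. Otherwise $E$ has finitely many components. In both cases $E/E^\circ$ is amenable. By Connes' theorem \cite[Corollary 6.9]{Co76}, all unitary representations of an lcsc group with amenable component group generate injective von Neumann algebras. We apply this to the central extension of $E$ by $\mathbb T$ defined by $\kappa$. It follows that $\kappa(E)' \subset \rB(\sK)$ is injective. This algebra contains the image of $G_1$. It is finite, because it embeds into $\rB(z\sH)^S$. Composing a tracial state on it with a conditional expectation, we get a $G_1$-invariant state on $\rB(\sK)$, and hence on $\rB(\sH)$. This is a contradiction.

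Secondly, assume that $E$ is discrete. Since the first projection is injective on $\Lambda$, the group $S$ is a discrete subgroup of $H_1$. Let $D$ be a fundamental domain of $H_1/S$ and let $x_1 \in N_1$ be a fundamental element. Set
$$a = \int_D x_1(e, h) z \dd h \in \rB(\sK) \otimes 1.$$
Then $\sum_{s \in S} s \cdot a = z$, so $0 < \Tr(a) = \Tr^S(z) < \infty$. This forces $\dim \mathscr X < \infty$. But then $G_2$ fixes a state on $\rB(\sH)$, a contradiction.
\end{proof}

\end{document}
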